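\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\R{{\mathbb R}}
\def\K{{\mathcal K}_n}
\def\G{{\mathcal G}}
\def\F{{\mathcal F}}
\def\conv{\operatorname{conv}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\inte{\operatorname{int}}

\begin{document}

\title{The radius of the Banach--Mazur compactum of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By John's theorem, every convex body in $\R^n$ is within Banach--Mazur distance $n$ of the Euclidean ball, and the simplex shows that this is sharp. We ask what can be gained if the ball is replaced by another fixed body.

We construct a convex body whose distance to every convex body in $\R^n$ is at most $Cn/(\log n)^{1/36}$, and we show that no body achieves $cn/\log n$. The radius of the compactum of all convex bodies is therefore $o(n)$, yet equal to $n$ up to a logarithmic factor.

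This answers both parts of a problem of Lassak and Szarek in all sufficiently large dimensions. The first part is answered in every dimension.
\end{abstract}

\section{Introduction.}

The Banach--Mazur distance $d(K,L)$ measures how well one convex body can be approximated by an affine image of another. For centrally symmetric bodies its large scale behavior is classical. Every such body is within $\sqrt n$ of the Euclidean ball \cite{John}, and two of them can be $cn$ apart \cite{Gluskin}. Thus the symmetric compactum has radius of order $\sqrt n$, and the ball is, up to a constant, the best possible center.

Much less is known about the class $\K$ of all convex bodies in $\R^n$. Bizeul and Klartag \cite{BK} recently determined its diameter up to logarithms: $d(K,L)\le Cn\log^a n$. For the \emph{radius}
$$
r_n=\inf_{L\in\K}\ \sup_{K\in\K}\ d(K,L),
$$
John's theorem gives $r_n\le n$. Since the simplex is at distance $n$ from the ball, the triangle inequality gives $r_n\ge\sqrt n$. In their survey, Lassak and Szarek \cite[Problem 9]{LS} ask whether either bound can be improved at all:
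\begin{quote}
For $n\ge3$, (i) is $r_n<n$, and (ii) is $r_n>\sqrt n$?
\end{quote}

We show that neither bound is of the right order. For $n\ge 2$,
\begin{equation}\label{main}
c\,\frac{n}{\log n}\ \le\ r_n\ \le\ C\,\frac{n}{(\log n)^{1/36}} .
\end{equation}
The upper estimate is Theorem \ref{upper}, our main result. It says that John's factor $n$ can be beaten, for all bodies at once, by a single model body. The lower estimate is Theorem \ref{lower}. It shows that, unlike in the symmetric case, radius and diameter agree up to logarithms. Theorem \ref{strict} gives $r_n<n$ in every dimension $n\ge2$. We do not determine the exponent of the logarithm in (\ref{main}), and we answer (ii) only for large $n$.

Our starting point is an idea of Meyer, Sch\"utt and Werner \cite{MSW}. They treat the center of polarity as an unknown, and prove that for every proper affine invariant point $p$ and every $K\in\K$ there is a center $z$ with $p\big((K-z)^\circ\big)=0$. Ivanov \cite{Ivanov} used a center of this kind, which balances the vertices of a polar polytope, in a Helly-type problem. We need to balance at most $2n$ points of the polar that are themselves selected from $(K-z)^\circ$. Our selection is not continuous in $z$, so we do not apply the fixed point argument of \cite{MSW} directly. Instead we construct the points and the center together.

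The balanced points provide coordinates in which all far points of $K$ are nearly sparse. After a second, small move of the center, each far point splits into a few pieces taken from a family in which every coordinate is used by few members. The model body is a small ball with many random spikes, one for each local pattern that such a family can exhibit.

Several other ingredients have a known origin. The greedy growth of a determinant recalls Vaidya's volumetric center \cite{Vaidya}, and exponential tilting of a convex body goes back to Klartag \cite{Klartag}. The splitting uses the sunflower argument of Erd\H{o}s and Rado \cite{ER}. Averaging over radii to make a quantity vary slowly is familiar from Yu's property A \cite{Yu}. For the lower bound, the closest earlier work is that of Huang and Rudelson \cite{HR}. They obtained the order $n/\log N$ for approximation by polytopes with $N$ vertices, when the center is prescribed to be the centroid or the Santal\'o point. We use test functionals of their type, together with a counting argument in the spirit of \cite{LRT}, on bodies for which no center is better than another by more than a constant factor in this argument.

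Section \ref{background} collects notation and the facts we quote. Section \ref{centers} contains the choice of the center and the technical lemmas. The theorems are stated and proved in Section \ref{theorems}, and Section \ref{examples} discusses examples.

\section{Notation and background material.}\label{background}

We write $|x|$ for the Euclidean norm, $\|x\|_1$ for the $\ell_1$-norm, $B_2^n$ and $B_1^n$ for their unit balls, and $[N]=\{1,\dots,N\}$. For $S\subset[N]$, $x_S$ is the vector obtained from $x\in\R^N$ by setting the coordinates outside $S$ to zero. If $0\in\inte K$, then $K^\circ$ is the polar body and $\|x\|_K=\inf\{t>0: x\in tK\}$ is the gauge. The letters $c,C$ denote positive absolute constants. For $K,L\in\K$,
$$
d(K,L)=\inf\{\lambda\ge1:\ K-x\subset T(L-y)\subset\lambda(K-x)\},
$$
where the infimum is also over $x,y\in\R^n$ and $T\in GL_n$.

We use the following standard facts.

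\medskip\noindent
{\bf (F1)} \cite{John,Ball} Let $n\ge3$. If $B_2^n$ is the ellipsoid of minimal volume containing $K$, there are at most $n^2$ unit vectors $v_j\in K$ and numbers $c_j>0$ with $\sum c_jv_j=0$ and $x=\sum c_j\langle x,v_j\rangle v_j$ for all $x$. In particular $\sum c_j=n$. In every dimension, if $B_2^n$ is the ellipsoid of maximal volume in $K$, then $K\subset nB_2^n$.

\medskip\noindent
{\bf (F2)} \cite{Leichtweiss,Palmon} $d(K,B_2^n)=n$ only if $K$ is a simplex.

\medskip\noindent
{\bf (F3)} \cite{BMP} A nonnegative random variable $\xi$ with a log-concave density satisfies $\mathbb E\xi^k\le k!\,(\mathbb E\xi)^k$ for all integers $k\ge1$.

\medskip\noindent
{\bf (F4)} \cite[Theorem II.13]{DS} Let $G$ be an $n\times k$ matrix with independent $N(0,1/n)$ entries, and let $t>0$. Then $\|G\|\le1+\sqrt{k/n}+t$ with probability at least $1-e^{-nt^2/2}$. If $k\le n$, then with the same probability $|Gx|\ge(1-\sqrt{k/n}-t)|x|$ for all $x$.

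\medskip\noindent
{\bf (F5)} \cite{Ball} Let $\theta$ be uniform on $S^{n-1}$. If $|u|=1$, then $\mathbb P(\langle\theta,u\rangle\ge t)\le e^{-nt^2/2}$. If $P$ is an orthogonal projection of rank at most $k$, then $\mathbb P(|P\theta|\ge\sqrt{k/n}+t)\le2e^{-cnt^2}$.

\medskip\noindent
{\bf (F6)} An $\varepsilon$-separated subset of a ball of radius $R$ in a $k$-dimensional normed space has at most $(1+2R/\varepsilon)^k$ elements.

\section{Centers and local systems.}\label{centers}

The first lemma chooses a center together with at most $2n$ points of the polar.

\begin{lemma}\label{frame}
For every $K\in\K$ there are $z\in\inte K$ and a linear map $A:\R^n\to\R^{2n}$ such that
$$
\|x\|_{K-z}\le20|Ax|\quad(x\in\R^n),\qquad \|A(y-y')\|_1\le10n\quad(y,y'\in K).
$$
\end{lemma}

\begin{proof}
All functions $f,f_i$ below are affine and nonnegative on $K$. Among the $n$-tuples with $f_1+\dots+f_n\le n$ on $K$, choose one that maximizes $\Delta=|\det(\nabla f_1,\dots,\nabla f_n)|$. The maximum exists by compactness, and $\Delta>0$.

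Suppose that $f_1,\dots,f_j$ have been chosen, where $n\le j<2n$. Put
$$
F_j=\sum_{i\le j}f_i,\qquad H_j=\sum_{i\le j}\nabla f_i\otimes\nabla f_i .
$$
Let $\mu_j$ be the probability measure on $K$ with density proportional to $e^{F_j}$, and let $z_j\in\inte K$ be its barycenter. If there is an $f$ with
\begin{equation}\label{violate}
f(z_j)=\tfrac12\qquad\text{and}\qquad\langle H_j^{-1}\nabla f,\nabla f\rangle>100,
\end{equation}
we set $f_{j+1}=f$. Otherwise we stop.

The distribution of $f_{j+1}$ under $\mu_j$ is log-concave with mean $\frac12$. By (F3), $\int e^{f_{j+1}}d\mu_j\le\sum_k2^{-k}=2$. Hence $\int_Ke^{F_j}\le(2e)^n\operatorname{vol}K$ for every $j\le2n$ that is reached. For $y\in K$ we have $F_j\ge F_j(y)/2$ on $(y+K)/2$. Therefore $2^{-n}e^{F_j(y)/2}\le(2e)^n$, and so
\begin{equation}\label{balanced}
F_j\le5n\quad\text{on }K .
\end{equation}

Assume that $j=2n$ is reached. By (\ref{balanced}) and the maximality of $\Delta$, any $n$ of the gradients have determinant at most $5^n\Delta$ in absolute value. The Cauchy--Binet formula gives $\det H_{2n}\le\binom{2n}{n}25^n\Delta^2\le100^n\Delta^2$. But by (\ref{violate}) each step multiplies the determinant by more than $101$. This is a contradiction, so we stop at some $j<2n$.

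Let $z=z_j$ and let $A$ have rows $\nabla f_1,\dots,\nabla f_j,0,\dots,0$. For $h\in(K-z)^\circ$, the function $f(y)=\frac12(1-\langle h,y-z\rangle)$ does not satisfy (\ref{violate}). Hence $\langle H_j^{-1}h,h\rangle\le400$, so $\langle h,x\rangle\le20|Ax|$. This is the first inequality. The second follows from $\|A(y-y')\|_1\le F_j(y)+F_j(y')$ and (\ref{balanced}).
\end{proof}

\begin{remark}
Write $f_i(y)=f_i(z)(1-\langle h_i,y-z\rangle)$ with $h_i\in(K-z)^\circ$. Then (\ref{balanced}) implies $-\sum_if_i(z)h_i\in5n(K-z)^\circ$. This is our substitute for the equation $p\big((K-z)^\circ\big)=0$ of \cite{MSW}.
\end{remark}

The next lemma shows that a move of the center makes $K$ large along any subspace of small dimension.

\begin{lemma}\label{loewner}
Let $B_2^n$ be the ellipsoid of minimal volume containing $K$, and let $v_j$ be as in {\rm(F1)}.

(i) $\|x\|_K\le n\max_j|\langle x,v_j\rangle|$ for all $x$.

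(ii) If $k>0$ and $Y$ is a subspace of dimension at most $k$, there is $w\in K$ with $w+(nk)^{-1/2}(B_2^n\cap Y)\subset K$.
\end{lemma}

\begin{proof}
(i) Let $t=\max_j|\langle x,v_j\rangle|$. Then $x=\sum c_j(\langle x,v_j\rangle+t)v_j$, and the coefficients are nonnegative with sum $nt$.

(ii) Let $\beta_j$ be the length of the orthogonal projection of $v_j$ onto $Y$. Then $\sum c_j\beta_j^2\le k$, so $\sum c_j\beta_j\le\sqrt{nk}$. Put $\rho=(nk)^{-1/2}$ and $w=\rho\sum c_j\beta_jv_j$. For $x\in B_2^n\cap Y$,
$$
w+\rho x=\rho\sum c_j(\beta_j+\langle x,v_j\rangle)v_j .
$$
The coefficients are nonnegative with sum at most $1$, and $0\in K$.
\end{proof}

For the rest of this section, and in Subsection \ref{sub:upper}, $n$ is larger than a suitable absolute constant and
$$
\ell=\lfloor(\log n)^{1/36}\rfloor,\qquad m=\ell^6,\qquad\eta=\ell^{-7},\qquad s=3\ell^{14},
$$
$$
b=s^2(2s+1)^s,\qquad D=b^{3ms+1},\qquad N=2n .
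$$
Then $\log(sD)\le C\ell^{34}\log\ell$, and therefore
\begin{equation}\label{growth}
(sD)^\ell\le n^{1/4}.
\end{equation}

\begin{definition}
A \emph{grid vector} is a vector in $\R^N$ with at most $s$ nonzero coordinates, all of them in $s^{-1}\mathbb Z\cap[-1,1]$.

A \emph{local system} is a set $\G$ of nonzero grid vectors such that every $a\in[N]$ lies in the support of at most $D$ members of $\G$.

A \emph{$\G$-sum} is a vector $y$ with $|y|\le1$ which is a sum of at most $m$ members of $\G$ with pairwise disjoint supports. The empty sum $0$ is allowed.
\end{definition}

Outside a small set of coordinates, every convex subset of $B_1^N$ is described by a local system.

\begin{lemma}\label{local}
Let $X\subset B_1^N$ be nonempty and convex. There are $H\subset[N]$ with $|H|\le\eta^4n$ and a local system $\G$ with the following properties.

(i) For every $g\in\G$ there is $x\in X$ with $|g-x_{H^c}|\le\eta$.

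(ii) For every $x\in X$ there is a $\G$-sum $y$ with $|x_{H^c}-y|\le\ell^{-3}$.
\end{lemma}

\begin{proof}
For $x\in X$ let $\sigma(x)=\{a:|x_a|\ge1/s\}$, so that $|\sigma(x)|\le s$. Let $[x]$ denote the result of rounding each coordinate of $x$ towards zero to a multiple of $1/s$.

\medskip\noindent
{\it Step 1. For each $S\subset[N]$ with $|S|\le s$ there is $\tau(S)\subset[N]\setminus S$ with $|\tau(S)|\le b$ such that}
\begin{equation}\label{transversal}
x\in X\ \text{ and }\ \sigma(x)\cap\tau(S)=\emptyset\quad\Longrightarrow\quad\dist([x_S],X)\le\eta .
\end{equation}
There are at most $(2s+1)^s$ possible values $q$ of $[x_S]$. Fix one with $\dist(q,X)>\eta$, and consider sequences $x^1,\dots,x^j\in X$ with $[x^i_S]=q$ whose \emph{petals} $\sigma(x^i)\setminus S$ are pairwise disjoint. Repetitions are allowed.

No such sequence has length $s$. Indeed, its average $\bar x\in X$ would satisfy $|\bar x_a-q_a|\le1/s$ on $S$ and $|\bar x_a|\le2/s$ outside $S$. Since $\|\bar x\|_1\le1$, this would give $|\bar x-q|^2\le1/s+2/s=\eta^2$.

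Take a sequence that cannot be extended. The union of its petals has at most $s^2$ elements, and it meets the petal of every $x\in X$ with $[x_S]=q$. Let $\tau(S)$ be the union of these sets over all such $q$. Then (\ref{transversal}) holds.

\medskip\noindent
{\it Step 2. Definition of $H$ and $\G$.}
We define families $\F_t$ of subsets of $[N]$, and sets $H_t$, for $1\le t\le ms$. Let $\F_1$ consist of all singletons. Once $\F_t$ is defined, let $H_t$ be the set of points that lie in more than $b^{3t-2}$ members of $\F_t$. In particular $H_1=\emptyset$. For $t\ge2$, let $\F_t$ consist of the unions $S\cup S'$ with at most $s$ elements such that, for some $1\le i<t$,
$$
S\in\F_i,\qquad S'\in\F_{t-i},\qquad(\tau(S)\cap S')\setminus H_{t-i}\ne\emptyset .
$$
We claim that $|\F_t|\le Nb^{3t-3}$. This is clear for $t=1$. For $t\ge 2$, we choose first $S$, then a point of $\tau(S)\setminus H_{t-i}$, and then $S'$ through that point. By induction, and since $t\le ms\le b$,
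$$
|\F_t|\le\sum_{i<t}Nb^{3i-3}\cdot b\cdot b^{3(t-i)-2}\le tNb^{3t-4}\le Nb^{3t-3}.
$$
It follows that $|H_t|\le sN/b$. Hence $H=\bigcup_{t\le ms}H_t$ satisfies
$$
|H|\le ms^2N/b\le N/s^2\le\eta^4n .
$$

Let $\G$ consist of the nonzero vectors $q_{H^c}$, where $q$ is a grid vector supported in a member of $\bigcup_t\F_t$ and $\dist(q,X)\le\eta$. A point outside $H$ lies in at most $\sum_{t\le ms}b^{3t-2}\le b^{3ms}$ members of $\bigcup_t\F_t$, and each of them supports at most $b$ grid vectors. So $\G$ is a local system. Property (i) holds by construction (we may assume that $X$ is closed, after replacing $\eta$-approximation by points of the closure with a limit; in our application $X$ is compact).

\medskip\noindent
{\it Step 3. Proof of (ii).}
Fix $x\in X$. We keep a list of subsets of $\sigma(x)$. Each entry has a level $t$ and belongs to $\F_t$, and two different entries may intersect only inside $H$. We start with the singletons $\{a\}$ such that $|x_a|\ge1/m$, at level $1$. There are at most $m$ of them.

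Suppose that an entry $S$, of level $t$, admits a point $a\in\tau(S)\cap\sigma(x)$.
\begin{itemize}
\item If $a\in H$, or if $a$ lies in no other entry, replace $S$ by $S\cup\{a\}$, at level $t+1$.
\item Otherwise $a\notin H$ lies in exactly one other entry $S'$, of level $t'$. Replace $S$ and $S'$ by $S\cup S'$, at level $t+t'$.
\end{itemize}
Follow each initial singleton through these replacements. Its descendant never shrinks and has at most $s$ elements, and every step enlarges at least one descendant. So there are at most $m(s-1)$ steps. A step raises the sum of the levels by at most one, so all levels stay at most $ms$. By the definition of the $\F_t$, both operations preserve the properties of the list.

Let $S_1,\dots,S_j$ be the final list, $j\le m$. By (\ref{transversal}), each $[x_{S_i}]_{H^c}$ is zero or belongs to $\G$. These vectors have disjoint supports. Their sum $y$ satisfies $|y|\le\|x\|_1\le1$, so it is a $\G$-sum. Every coordinate of $x_{H^c}-y$ is at most $1/m$ in absolute value, and $\|x_{H^c}-y\|_1\le1$. Hence $|x_{H^c}-y|\le m^{-1/2}=\ell^{-3}$.
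\end{proof}

We now combine the three lemmas. We identify $\R^N$ with the first summand of $\R^N\oplus\R^n$. Fix a maximal $\frac1n$-separated subset $\mathcal V$, for the operator norm, of the set of linear isometries $\R^n\to\R^N\oplus\R^n$. Fix also a maximal $\frac1n$-separated subset $\mathcal U$ of $B_2^n$.

\begin{definition}
A \emph{datum} is a triple $(\G,V,u)$, where $\G$ is a local system, $V\in\mathcal V$, and $u=(u_1,\dots,u_{n^2})\in\mathcal U^{n^2}$.
\end{definition}

\begin{proposition}\label{normal}
Every convex body in $\R^n$ has an affine image $K$ for which there is a datum $(\G,V,u)$ with the following properties. Here $K_*=K/(10n)$.

(a) $B_2^n\subset40K$.

(b) $\|x\|_K\le4\ell^7\big(\max_j|\langle x,u_j\rangle|+|x|/n\big)$ for all $x$.

(c) Every $g\in\G$ satisfies $\dist(g,VK_*)\le4\ell^{-7}$.

(d) For every $x\in K_*$ there is a $\G$-sum $y$ with $|Vx-y|\le2\ell^{-3}$.
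\end{proposition}

\begin{proof}
Start with an affine image $K'$ whose minimal ellipsoid is $B_2^n$. Let $z_1$ and $A$ be given by Lemma \ref{frame}. Since $z_1/2\in K'$, the compact convex set
$$
X=\tfrac1{10n}A(K'-z_1/2)
$$
is contained in $B_1^N$. Let $H$ and $\G$ be given by Lemma \ref{local}. Define a new Euclidean norm on $\R^n$ by
$$
|x|_\bullet=|V_0x|,\qquad V_0x=\big((Ax)_{H^c},\ \eta nx\big)\in\R^N\oplus\R^n .
$$
Let $E=\{x:(Ax)_H=0\}$, and let $Y$ be its orthogonal complement for $|\cdot|_\bullet$. Then $\dim Y\le|H|\le\eta^4n$. Lemma \ref{loewner}(ii) gives $w\in K'$ with
\begin{equation}\label{shift}
\tfrac1{\eta^2n}(B_2^n\cap Y)\subset K'-w .
\end{equation}
Our final center is $z=z_1/2+\eta w\in K'$. As $0\in K'$ and $\eta\le\frac14$, convexity gives
\begin{equation}\label{three}
\tfrac12(K'-z_1)+\tfrac14K'+\eta(K'-w)\subset K'-z .
\end{equation}
Each of the three summands contains $0$. Let $K$ be the body $K'-z$, written in coordinates that are orthonormal for $|\cdot|_\bullet$. Until the last paragraph we keep the old coordinates.

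Let $|x|_\bullet\le1$ and write $x=x_1+x_2$ with $x_1\in E$ and $x_2\in Y$. Then $|Ax_1|\le1$, so $x_1\in20(K'-z_1)$. Also $|x_2|\le1/(\eta n)$, so $x_2\in\eta(K'-w)$ by (\ref{shift}). Now (\ref{three}) gives $x\in40(K'-z)$, which is (a).

By (\ref{three}) and Lemma \ref{loewner}(i), $\|x\|_{K'-z}\le4n\max_j|\langle x,v_j\rangle|$. The functionals $\eta n\langle\cdot,v_j\rangle$ have norm at most $1$ with respect to $|\cdot|_\bullet$. Replacing them by nearest elements of $\mathcal U$, with repetitions if necessary, gives (b).

Finally, let $y\in K'$ and put $x=(y-z)/(10n)$ and $\xi=A(y-z_1/2)/(10n)\in X$. We have $|Aw|\le10n$ and $|y-z|\le2$. Therefore
$$
|V_0x-\xi_{H^c}|\le\eta+\eta/5\le2\eta,
$$
and in particular $|x|_\bullet\le2$. In the new coordinates $V_0$ is an isometry. Replacing it by a nearest $V\in\mathcal V$ moves $V_0x$ by at most $2/n\le\eta$. Thus (c) and (d) follow from Lemma \ref{local}.
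\end{proof}

There are too many local systems to treat them independently. We therefore encode each of them by what can be seen from one coordinate at a time.

\begin{definition}
Let $\G$ be a local system, $a\in[N]$ and $1\le r\le\ell$. A \emph{chain of length $r$ from $a$} is a sequence $g_1,\dots,g_r\in\G$ such that $a\in\supp g_1$ and consecutive supports intersect. The \emph{view} $\G(a,r)$ is the set of all terms of such chains.

Let $\Lambda$ be the set of all triples $(a,r,\G(a,r))$, as $\G$ runs over all local systems. Define an isometry $\Phi_\G:\R^N\to\R^\Lambda$ by
$$
\Phi_\G e_a=\frac1{\sqrt\ell}\sum_{r=1}^\ell e_{(a,r,\G(a,r))} .
$$
Let $\Psi\subset\R^\Lambda$ be the set of all vectors $\Phi_\G y$, where $\G$ is a local system and $y$ is a $\G$-sum.
\end{definition}

Note that $0\in\Psi$ and that $|\psi|\le1$ for all $\psi\in\Psi$.

\begin{lemma}\label{count}
We have $|\Psi|\le e^{\sqrt n}$, and there are at most $e^{n^4}$ data.
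\end{lemma}

\begin{proof}
Terms of a chain may be repeated, so every element of a view is the last term of a chain. By (\ref{growth}), a view therefore has at most $(sD)^\ell\le n^{1/4}$ elements. There are at most $(N(2s+1))^s\le n^{2s}$ grid vectors. Hence $|\Lambda|\le N\ell(n^{2s}+1)^{n^{1/4}}\le\exp(n^{1/3})$.

An element of $\Psi$ has at most $ms\ell$ nonzero coordinates, taken from a fixed set of $2s+1$ values that includes $0$. So $|\Psi|\le((2s+1)|\Lambda|)^{ms\ell}\le e^{\sqrt n}$.

A local system is the union of its views $\G(a,1)$, so there are at most $|\Lambda|^N$ local systems. By (F6), $|\mathcal V|\le(1+2n)^{3n^2}$ and $|\mathcal U|\le(1+2n)^n$. The bound on the number of data follows.
\end{proof}

The next lemma is the reason for averaging over $r$. Read through one local system, the vectors of any other system look like combinations of its own members.

\begin{lemma}\label{compare}
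Let $\G$ be a local system and $\psi\in\Psi$. Then
$$
\Phi_\G^*\psi=\sum_j\alpha_jg_j+e,
$$
where the sum has at most $m$ terms, $g_j\in\G$, $0\le\alpha_j\le1$, and $|e|\le1/\ell$.
\end{lemma}

\begin{proof}
Write $\psi=\Phi_{\G'}y$, where $y=\sum g_j$ is a $\G'$-sum. Let $\rho(a)$ be the number of $r\le\ell$ with $\G(a,r)=\G'(a,r)$. Then $\Phi_\G^*\Phi_{\G'}e_a=\frac{\rho(a)}\ell e_a$.

Let $g\in\G'$ and $a,a'\in\supp g$, and suppose that $\G(a,r)=\G'(a,r)$. Since $g\in\G'(a,r)$, we get $g\in\G$. If $r\ge2$, take a chain of length $r-1$ from $a'$ in one of the two systems. Putting $g$ in front gives a chain of length $r$ from $a$. So all its terms lie in the common view, and it is also a chain in the other system. Thus $\G(a',r-1)=\G'(a',r-1)$.

It follows that $\rho$ varies by at most $1$ on $\supp g$, and that $g\in\G$ unless $\rho$ vanishes on $\supp g$. Put $\alpha_j=\frac1\ell\max\{\rho(a):a\in\supp g_j\}$ and discard the terms with $\alpha_j=0$. The supports of the $g_j$ are disjoint, so the remainder $e$ satisfies $|e_a|\le|y_a|/\ell$ for all $a$.
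\end{proof}

\section{The main theorems.}\label{theorems}

\begin{theorem}\label{upper}
For every $n\ge2$ there is $L_n\in\K$ such that
$$
d(K,L_n)\le C\,\frac n{(\log n)^{1/36}}\qquad\text{for all }K\in\K .
$$
\end{theorem}

No choice of the model body gains more than a logarithm.

\begin{theorem}\label{lower}
For all sufficiently large $n$ and every $L\in\K$ there is $K\in\K$ with
$$
d(K,L)\ge\frac n{150\log n}.
$$
\end{theorem}

Since $r_n\ge1$, Theorems \ref{upper} and \ref{lower} give (\ref{main}). Theorem \ref{upper} improves on John's bound only in very high dimensions. A compactness argument covers the remaining ones.

\begin{theorem}\label{strict}
For every $n\ge2$ we have $r_n<n$.
\end{theorem}

\subsection{Proof of Theorem \ref{upper}.}\label{sub:upper}

For bounded $n$ the statement follows from John's theorem. So let $n$ be large, and put $\delta=\ell^{-2}$ and $\nu=n^5$. Let $G_1,\dots,G_\nu:\R^\Lambda\oplus\R^n\to\R^n$ be independent matrices with independent $N(0,1/n)$ entries. We regard $\Psi$ as a subset of the first summand. The model body is
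\begin{equation}\label{model}
L_n=14\,\delta B_2^n+\ell\,\conv\{G_i\psi:\ i\le\nu,\ \psi\in\Psi\}.
\end{equation}

Fix a datum $(\G,V,u)$. Then $J=\Phi_\G\oplus\mathrm{Id}$ and $W=JV$ are isometries into $\R^\Lambda\oplus\R^n$. The $n\times n$ matrix $Q_i=G_iW$ has independent $N(0,1/n)$ entries, and is almost surely invertible. Write its polar decomposition as $Q_i=O_i|Q_i|$, and put
$$
T_i=O_i\max(|Q_i|,\delta).
$$
Thus $T_i$ is $Q_i$ with all singular values below $\delta$ raised to $\delta$. Let $P_i$ be the spectral projection of $|Q_i|$ for $[0,\delta)$. Then
\begin{equation}\label{svd}
\|T_i^{-1}\|\le\delta^{-1},\qquad|T_ix-Q_ix|\le\delta|P_ix|,\qquad|x-T_i^{-1}Q_ix|\le|P_ix| .
\end{equation}
We call the index $i$ \emph{good} for the datum if, for all $\psi\in\Psi$, $j\le n^2$ and $i'\ne i$,
\begin{enumerate}
\item[(G1)] $\|G_iJ\|\le4$;
\item[(G2)] $|P_iW^*\psi|\le4/\ell$;
\item[(G3)] $|\langle T_i^{-1}G_i(\psi-WW^*\psi),u_j\rangle|\le n^{-1/8}$;
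\item[(G4)] $|\langle T_i^{-1}G_{i'}\psi,u_j\rangle|\le n^{-1/8}|G_{i'}\psi|$.
\end{enumerate}

\begin{lemma}\label{good}
With positive probability, $|G_i\psi|\le2$ for all $i\le\nu$ and $\psi\in\Psi$, and every datum has a good index.
\end{lemma}

\begin{proof}
By (F4) with $k=1$ and Lemma \ref{count}, the first assertion fails with probability at most $\nu e^{\sqrt n}e^{-n/4}=o(1)$.

Fix a datum and an index $i$. We estimate the probability that each condition fails, using that $1/\delta$ is at most a power of $\log n$.

(G1) The matrix $G_iJ$ is an $n\times3n$ Gaussian matrix. By (F4) the probability is $o(1)$.

(G2) Let $k=\lceil4\delta n\rceil$. Apply (F4), with $t=\delta$, to the first $n-k$ columns of $Q_i$. With probability $1-o(1)$ we get $|Q_ix|\ge\delta|x|$ on a subspace of codimension $k$, and then $\operatorname{rank}P_i\le k\le5\delta n$. Given its rank, $P_i$ is a uniformly distributed projection. Use (F5) with $t=\sqrt\delta=1/\ell$ and take a union bound over $\Psi$. The probability is $o(1)+2e^{\sqrt n}e^{-c\delta n}=o(1)$.

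(G3) The vector $\psi-WW^*\psi$ is orthogonal to the range of $W$, so its image under $G_i$ is independent of $Q_i$. Given $Q_i$, the inner product is a centered Gaussian variable of variance at most $1/(\delta^2n)$. The probability is at most $2n^2e^{\sqrt n}\exp(-\delta^2n^{3/4}/2)=o(1)$.

(G4) Condition on all $G_{i'}$ with $i'\ne i$. The law of $T_i$ is invariant under left multiplication by orthogonal matrices. So the inner product is distributed as $|G_{i'}\psi|\langle\theta,(T_i^{-1})^*u_j\rangle$, where $\theta$ is uniform on $S^{n-1}$ and independent of $T_i$. By (F5), the conditional probability is at most $2\nu n^2e^{\sqrt n}\exp(-\delta^2n^{3/4}/2)=o(1)$.

For $I\subset[\nu]$ and $i\in I$, let $E_{i,I}$ be the event that $i$ violates one of (G1)--(G3), or violates (G4) for some $i'\notin I$. Given the matrices $G_{i'}$ with $i'\notin I$, the event $E_{i,I}$ depends only on $G_i$. So these events are conditionally independent, and each has conditional probability at most $2^{-8}$.

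Suppose that no index is good. For every $i$ that satisfies (G1)--(G3), choose an index $f(i)\ne i$ for which (G4) fails. Take a uniformly random subset $I_0$ of $[\nu]$. Let $I$ consist of those $i\in I_0$ for which $f(i)$ is undefined or lies outside $I_0$. The expected size of $I$ is at least $\nu/4$. Hence there is a set $I$ with $|I|\ge\nu/4$ such that $E_{i,I}$ holds for all $i\in I$.

Thus a given datum has no good index with probability at most $2^\nu(2^{-8})^{\nu/4}=2^{-n^5}$. By Lemma \ref{count} there are at most $e^{n^4}$ data.
\end{proof}

Fix matrices as in Lemma \ref{good}. Take any convex body, and let $K$ and $(\G,V,u)$ be given by Proposition \ref{normal}. Let $i$ be good for this datum, and write $G,Q,T,P$ for $G_i,Q_i,T_i,P_i$. We prove that
\begin{equation}\label{sandwich}
\frac\ell{10n}K\ \subset\ T^{-1}L_n\ \subset\ 1000\,K .
\end{equation}
This gives $d(K,L_n)\le10^4n/\ell$, and hence the theorem.

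\medskip\noindent
{\it The first inclusion.} Let $x\in K_*$. Choose $y$ as in (d), and put $\psi=Jy=\Phi_\G y\in\Psi$. By (G1),
$$
|Qx-G\psi|=|GJ(Vx-y)|\le8\ell^{-3}.
$$
Also $|x-W^*\psi|=|V^*(Vx-y)|\le2\ell^{-3}$, so $|Px|\le6/\ell$ by (G2). Now (\ref{svd}) gives $|Tx-G\psi|\le14\ell^{-3}$. Hence $\ell Tx\in\ell G\psi+14\delta B_2^n\subset L_n$.

\medskip\noindent
{\it The second inclusion.} By (\ref{svd}) and (a), $T^{-1}(14\delta B_2^n)\subset560K$. So it suffices to show that $\ell\|T^{-1}G_{i'}\psi\|_K\le440$ for all $i'\le\nu$ and $\psi\in\Psi$.

If $i'\ne i$, then $|T^{-1}G_{i'}\psi|\le2\ell^2$. By (b) and (G4),
$$
\ell\|T^{-1}G_{i'}\psi\|_K\le4\ell^8\big(2n^{-1/8}+2\ell^2/n\big)\le1 .
$$

If $i'=i$, write $T^{-1}G\psi=x_1+x_2+x_3$, where
$$
x_1=W^*\psi,\qquad x_2=T^{-1}Qx_1-x_1,\qquad x_3=T^{-1}G(\psi-WW^*\psi).
$$
We have $x_1=V^*\Phi_\G^*\psi$. By (c), $V^*g\in K_*+4\ell^{-7}B_2^n$ for every $g\in\G$. Since $0\in K$ and $m=\ell^6$, Lemma \ref{compare} yields
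$$
\ell x_1\in\ell m\big(K_*+4\ell^{-7}B_2^n\big)+B_2^n=\frac{\ell^7}{10n}K+5B_2^n .
$$
So $\ell\|x_1\|_K\le201$ by (a). Next, $\ell|x_2|\le4$ by (\ref{svd}) and (G2), so $\ell\|x_2\|_K\le160$. Finally, $|x_3|\le(2+4)\ell^2$ by (\ref{svd}) and (G1). Hence (b) and (G3) give $\ell\|x_3\|_K\le4\ell^8(n^{-1/8}+6\ell^2/n)\le1$. The total is at most $362$, which proves (\ref{sandwich}). \qed

\subsection{Proof of Theorem \ref{lower}.}

Let $q=\lceil24\log n\rceil$ and $k=\lfloor(n+1)/(q+1)\rfloor$. For large $n$ we have $k\ge n/(25\log n)$. Let $\Theta\subset S^{q-1}$ be a maximal set whose distinct elements have inner products at most $\frac12$. The caps $\{x:\langle x,\theta\rangle\ge\frac12\}$, $\theta\in\Theta$, cover the sphere. So $|\Theta|\ge e^{q/8}\ge n^3$ by (F5).

Write the points of $\R^{n+1}$ as $(t,y_1,\dots,y_k)$, where $t\in\R^{n+1-kq}$ and $y_j\in\R^q$. Note that $t$ has at least $k$ coordinates. For $I\subset\Theta$ put $A_I=\conv(\frac12B_2^q\cup I)$ and
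$$
K_I=\Big\{(t,y):\ t\ge0,\ \sum_it_i=1,\ y_j\in t_jA_I\ \text{ for }j\le k\Big\}.
$$
This is a convex body in an $n$-dimensional affine hyperplane, and $K_I\subset\sqrt2B_2^{n+1}$. For $j\le k$ and $\theta\in\Theta$, let $p_{j,\theta}$ be the point with $t_j=1$, $y_j=\theta$ and all other coordinates zero.

Let $\lambda=k/6$, and suppose that $d(K_I,L)<\lambda$ for every $I$. Then there are affine maps $F_I:\R^n\to\R^{n+1}$ and points $x_I\in K_I$ such that
$$
K_I\subset F_I(L)\subset x_I+\lambda(K_I-x_I).
$$
In particular $F_I(L)\subset nB_2^{n+1}$. Wherever the center $x_I$ lies, there is $j=j(I)\le k$ with $t_j(x_I)\le1/k$.

If $\theta\in I$, then $p_{j,\theta}\in K_I\subset F_I(L)$. If $\theta\notin I$, consider the linear functional
$$
h=\langle\theta,y_j\rangle-\tfrac12t_j .
$$
We have $h\le0$ on $K_I$, and $h(x_I)\ge-\frac32t_j(x_I)\ge-\frac3{2k}$. Hence $h\le\frac{3\lambda}{2k}=\frac14$ on $F_I(L)$, whereas $h(p_{j,\theta})=\frac12$. Since $h$ has norm $\sqrt5/2$, the distance from $p_{j,\theta}$ to $F_I(L)$ exceeds $\frac15$.

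Equip the $(n+1)^2$-dimensional space of affine maps $\R^n\to\R^{n+1}$ with the norm $\|F\|=\max_{x\in L}|F(x)|$. Then $\|F_I\|\le n$. By the previous paragraph, $\|F_I-F_{I'}\|>\frac15$ whenever $I\ne I'$ and $j(I)=j(I')$. Now (F6) gives
$$
2^{n^3}\le2^{|\Theta|}\le k(1+10n)^{(n+1)^2},
$$
which is false for large $n$. So $d(K_I,L)\ge k/6\ge n/(150\log n)$ for some $I$. \qed

\subsection{Proof of Theorem \ref{strict}.}

Let $\Delta$ be a regular simplex circumscribed about $B_2^n$, and let
$$
\Omega=\{u\in S^{n-1}:\ \tfrac{n+1}2u\in\Delta\}.
$$
The bodies whose maximal ellipsoid is $B_2^n$ form a compact set $\mathcal J$ for the Hausdorff metric. Let $\mathcal J_0$ consist of those $K\in\mathcal J$ for which some orthogonal image $\Delta'$ of $\Delta$ satisfies $0.8\,\Delta'\subset\inte K$ and $K\subset\inte(1.2\,\Delta')$. Then $\mathcal J_0$ is open in $\mathcal J$ and contains all simplices of $\mathcal J$.

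By (F1), (F2) and the continuity of $d$, there is $n'<n$ with $d(K,B_2^n)\le n'$ for all $K\in\mathcal J\setminus\mathcal J_0$. Choose $0<\varepsilon\le0.1$ with $(1+\varepsilon)n'<n$, and put
$$
L=\conv\big(B_2^n\cup(1+\varepsilon)\Omega\big).
$$
For $K\in\mathcal J\setminus\mathcal J_0$ we have $d(K,L)\le(1+\varepsilon)n'$.

Let $K\in\mathcal J_0$. We may assume that $\Delta'=\Delta$. Since $1+\varepsilon\le0.8\cdot\frac{n+1}2$, we have $L\subset K$. Let $x\in K\setminus\{0\}$. If $x/|x|\in\Omega$, then $|x|\le n$ gives $x\in\frac n{1+\varepsilon}L$. Otherwise $|x|\le1.2\cdot\frac{n+1}2\le0.9\,n\le\frac n{1+\varepsilon}$, with the same conclusion. Hence $r_n\le\max\{(1+\varepsilon)n',\,n/(1+\varepsilon)\}<n$. \qed

\section{Examples of model bodies.}\label{examples}

\noindent
{\bf Symmetric bodies.}
A centrally symmetric body is at distance at least $n$ from the simplex, because the simplex has Minkowski asymmetry $n$. By Theorem \ref{strict}, no symmetric body is a center of the compactum when $n\ge 2$. By Theorem \ref{upper}, none is even a center up to a constant factor as $n\to\infty$.

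\medskip\noindent
{\bf The simplex.}
The simplex is at distance $n$ from the ball, so the same two conclusions hold for it.

\medskip\noindent
{\bf The body $L_n$.}
By (\ref{model}) and Lemma \ref{good},
$$
14\ell^{-2}B_2^n\subset L_n\subset(2\ell+14\ell^{-2})B_2^n .
$$
So $d(L_n,B_2^n)\le C(\log n)^{1/12}$, and the model body is a mild perturbation of the ball. A power of $\log n$ is needed here. Indeed, if $L$ is within $n/t$ of the simplex, then $d(L,B_2^n)\ge t$ by the triangle inequality.

\begin{remark}
We have not tried to optimize the exponent $1/36$. It remains open whether $r_n$ is of order $n/\log n$.
\end{remark}

\end{document}
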